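\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{\mathrm i}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\half}{\tfrac12}
\renewcommand{\O}{\mathcal O}

\begin{document}

\title{\bf Level crossings and the audibility\\ of complete integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a converse to the Bohr--Sommerfeld rules in any number of degrees of freedom. Suppose that the eigenvalues of a single semiclassical operator, viewed as functions of $\hbar$, have no narrow avoided crossings. Under an open and dense twist condition, the classical Hamiltonian is then completely integrable near a non-resonant minimum, and near a Diophantine invariant torus. No commuting operator, symmetry, analyticity or closeness to a given model is assumed. Under a further open condition, which is generic for two degrees of freedom, the crossing of levels, the Bohr--Sommerfeld rule and quantum integrability are equivalent near the minimum. As a consequence, a generic integrable well of this kind is determined near its bottom by its spectrum, up to symplectomorphism, among all smooth wells.
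\end{abstract}

\section{Introduction}

This paper shows that complete integrability, near the bottom of a potential well or near a KAM torus, can be read off from the semiclassical spectrum of one operator. The proof combines degenerate perturbation theory for a pair of energy levels with an iteration of Nash--Moser type.

Charles, Pelayo and V\~u Ng\d{o}c \cite{CPV} proved that the joint spectrum of a quantum toric integrable system is a smoothly deformed lattice, and that it determines the classical system. In their theorem, as in the solution of the inverse problem for simple semitoric systems by Le Floch and V\~u Ng\d{o}c \cite{LV}, integrability is part of the data: one is given $n$ commuting operators. A spectrometer gives only the eigenvalues of the Hamiltonian. We ask whether these eigenvalues reveal that the other $n-1$ operators exist.

\subsection*{Integrability and the spectrum}

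Einstein \cite{E} observed that the Bohr--Sommerfeld rules presuppose a phase space filled with invariant tori. For quantum integrable systems these rules were established by Colin de Verdi\`ere \cite{CdV80} and Charbonnel \cite{Ch}. At the bottom of a non-resonant well they hold without any integrability, but only in the shrinking window $E\le\hbar^\gamma$, $\gamma>0$ (Sj\"ostrand \cite{Sj}, see also \cite{CV}). The eigenvalues in that window determine the formal Birkhoff normal form \cite{ISZ,GPU,CdV09}. This formal series does not tell whether the system is integrable, since flat perturbations do not change it.

In physics, following von Neumann and Wigner \cite{vNW} and Percival \cite{Pe}, level crossings are used as a signature of integrability; see for instance \cite{SM}. The mechanism was described by Noid, Koszykowski, Uzer and Marcus \cite{NKM,UNM} and by Ozorio de Almeida \cite{Oz}: a classical resonance opens an avoided crossing, whose width is a Fourier coefficient of the perturbation. We use this idea in Section~\ref{sec:cross}. To our knowledge, integrability has not previously been deduced from the crossing of levels. Any operator with pure point spectrum has abstract commuting partners \cite{EP}, so the issue is to find partners with a classical limit.

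The closest rigorous results that we know compare an operator with a given one. Popov and Topalov \cite{PT} obtain invariants of KAM tori along isospectral deformations. Hezari and Zelditch \cite{HZ} prove that a domain isospectral to an ellipse of small eccentricity is rationally integrable, and then that it is that ellipse. Henheik, Kaloshin, Li and Vig \cite{HKLV} study isospectral deformations of Liouville tori. The criterion below refers to no comparison operator.

\subsection*{Level crossings}

Let $n\ge2$. Let $P$ be a self-adjoint Weyl pseudodifferential operator on $\R^n$, with symbol $p+\hbar p_1+\cdots$ in one of the standard classes \cite{DS,CV}. The parameter $\hbar$ ranges over $(0,1]$. The main example is $P=-\frac{\hbar^2}2\Delta+V(x)$.

\begin{definition}\label{def:cross}
The \emph{levels of $P$ cross} near the energy $E$ if there are a neighborhood $\mathcal J$ of $E$ and a number $A\ge3$ with the following property. For each small $h>0$ there is a family $\mathcal F_h$ of at most $h^{-A}$ functions $f\in C^2([h,2h])$, with $|f''|\le h^{-A}$, such that
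\[
\Spec(P)\cap\mathcal J\subset\{f(\hbar)\mid f\in\mathcal F_h\}+\O(h^\infty),\qquad\text{uniformly for }\hbar\in[h,2h].
\]
\end{definition}

In a window of discrete spectrum the eigenvalues form $\O(h^{-n})$ curves, so the condition bears on their curvature. An avoided crossing of width $w$ produces a curvature of order $1/w$. The definition tolerates widths larger than a fixed power of $h$, and also widths $\O(h^\infty)$, such as those due to tunneling. It excludes the narrow avoided crossings that lie in between.

We call $P$ a \emph{well} if $p\ge0$ vanishes at exactly one point, this minimum is non-degenerate, and $\liminf_\infty p>0$. Put $I_l=(x_l^2+\xi_l^2)/2$. In suitable symplectic coordinates the quadratic part of $p$ is $\alpha\cdot I$, with $\alpha_l>0$. If the $\alpha_l$ are rationally independent, $p$ has a formal Birkhoff normal form
\[
F(I)=\alpha\cdot I+\half\, I\cdot QI+\cdots .
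\]
For a unit vector $e$, let $\Sigma_e=\{e\cdot\nabla F=0\}$. The well is \emph{twisted} if the following hold.
\begin{itemize}
\item[(T1)] The $\alpha_l$ are rationally independent, and no principal minor of $Q$ vanishes.
\item[(T2)] For each unit vector $e\perp\alpha$, the restriction of $e\cdot F''(I)e$ to $\Sigma_e$ has a non-zero $1$-jet at the origin, and the restriction of $e\cdot F''(I)I$ has a non-zero $2$-jet there.
\end{itemize}
For non-resonant $\alpha$, these are open and dense conditions on the $6$-jet of $p$, or of $V$ (Remark~\ref{rem:generic}).

\begin{theorem}[Level Crossing Theorem]\label{thm:main}
Let $P$ be a twisted well whose levels cross near $0$. Then $p$ is completely integrable near its minimum. More precisely, for every $N$ there is a $C^N$ symplectomorphism $\varphi$ from a neighborhood of $0\in\R^{2n}$ onto a neighborhood of the minimum such that $p\circ\varphi$ is a $C^N$ function of $I_1,\dots,I_n$.
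\end{theorem}

Thus if a twisted well has chaotic motion at arbitrarily low energies, however thin the chaotic set, no Bohr--Sommerfeld rule describes its spectrum modulo $\O(\hbar^\infty)$ in a fixed window.

A twisted well is \emph{transverse} if no coordinate of $Q^{-1}\alpha$ vanishes and, when $n\ge3$, all these coordinates have the same sign. This condition is open, and it is also dense when $n=2$. Under it we obtain a complete characterization. Let $\hat I_l=\Op(I_l)$, and let $\Pi_\delta$ be the spectral projector of $\hat I_1+\dots+\hat I_n$ on $[0,\delta]$.

\begin{theorem}[Spectral Characterization of Integrability]\label{thm:equiv}
For a twisted transverse well $P$, the following are equivalent.
\begin{itemize}
\item[\rm(i)] The levels of $P$ cross near $0$.
\item[\rm(ii)] A Bohr--Sommerfeld rule holds in a fixed window. That is, there are $\delta,E>0$ and a smooth function $\tilde F(I,\hbar)$ such that the eigenvalues of $P$ below $E$, in increasing order, agree up to a uniform $\O(\hbar^\infty)$ with the smallest of the numbers
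\[
\tilde F\bigl(\hbar(m+\half),\hbar\bigr),\qquad m\in\N^n,\quad\hbar|m|\le\delta .
\]
\item[\rm(iii)] $P$ is quantum integrable near the minimum. That is, there are self-adjoint pseudodifferential operators $P_1=P,P_2,\dots,P_n$ which commute microlocally near the minimum, and whose principal symbols have linearly independent Hessians there.
\item[\rm(iv)] There are a unitary Fourier integral operator $\mathcal V$, a smooth function $\tilde F$ and $\delta>0$ such that $\bigl(\mathcal V^*P\mathcal V-\tilde F(\hat I,\hbar)\bigr)\Pi_\delta=\O(\hbar^\infty)$.
\end{itemize}
\end{theorem}

The implications (iii)$\Rightarrow$(iv)$\Rightarrow$(ii) are the normal form and the spectral theorem of \cite{CPV} at a vertex of the polytope. The new implication is (i)$\Rightarrow$(iv).

\subsection*{Isospectrality}

Let $F_k$ be the homogeneous part of degree $k$ of $F$. We call the well \emph{separating} if, for some $r\ge2$, the map $(F_1,\dots,F_r)$ is an injective immersion of the simplex $\{I\in\R_{\ge0}^n\mid\alpha\cdot I=1\}$. This is again an open and dense condition.

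\begin{cor}[Isospectral Theorem]\label{cor:iso}
Let $P$ be a twisted transverse well which is quantum integrable near its minimum. Let $P'$ be any well on $\R^n$ whose eigenvalues below some $E>0$ agree with those of $P$ up to a uniform $\O(\hbar^\infty)$. Then $P'$ is quantum integrable near its minimum.

If moreover $P$ is separating, then $p'=p\circ\varphi$ for a smooth symplectomorphism $\varphi$ between neighborhoods of the minima, and a unitary Fourier integral operator conjugates $P'$ to $P$ microlocally there.
\end{cor}

For example, the first assertion applies to a generic separable potential $\sum V_l(x_l)$ whose anharmonicities $Q_{ll}$ have the same sign. Both assertions apply to a generic separable potential in the plane.

\subsection*{Invariant tori}

The method also works at higher energies. Let $\mathcal T\subset p^{-1}(E)$ be a smooth embedded invariant Lagrangian torus, on which the flow is smoothly conjugate to a linear flow with Diophantine frequency $\alpha$. Let $I_0$ be its vector of actions $\frac1{2\pi}\oint\xi\,dx$. The Birkhoff normal form $F$ along $\mathcal T$ is a formal series at $I_0$. We call $\mathcal T$ \emph{twisted} if $\det F''(I_0)\ne0$ and (T2) holds with the origin replaced by $I_0$.

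\begin{theorem}[Level Crossing Theorem for Tori]\label{thm:tori}
If the levels of $P$ cross near $E$, then every twisted Diophantine torus in $p^{-1}(E)$ has a neighborhood on which $p$ admits smooth action-angle coordinates.
\end{theorem}

So whenever resonance zones accumulate on a twisted KAM torus, the spectrum has narrow avoided crossings, whatever the dynamics in the rest of phase space.

In the usual KAM iteration, the Fourier coefficient of index $j$ of the remainder cannot be removed near the resonance $j\cdot\nabla F=0$. We show that the spectral hypothesis forces this coefficient to be much smaller on the resonance than the remainder itself. The iteration then converges without deleting any part of phase space.

\section{Model for a well}\label{sec:model}

\subsection*{Weyl calculus}

Write $z_l=x_l+\ii\xi_l$. The functions $I_l$ generate an action of $\T^n$ on $\R^{2n}$. A function $f$ has \emph{weight} $j\in\Z^n$ if $\{I_l,f\}=\ii j_lf$ for all $l$. It then vanishes to order $|j_l|$ on $\{z_l=0\}$. We write $f=\sum_jf^{(j)}$ for the decomposition into weights.

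A smooth invariant function has the form $f=F(I)$, and $\partial_{I_l}$ acts on it as $x_l^{-1}\partial_{x_l}$. Hence $\|F\|_{C^r}\lesssim\|f\|_{C^{2r}}$ and $\|\nabla F\circ I\|_{C^r}\lesssim\|f\|_{C^{r+2}}$. We extend $F$ from $\R^n_{\ge0}$ to $\R^n$ by a fixed linear operator which is bounded in every $C^r$ norm.

Let $e_m$, $m\in\N^n$, be the Hermite basis, so that $\hat Ie_m=\hbar(m+\half)e_m$. We use the following standard facts \cite{DS,Ch83}, for symbols supported in a fixed ball. In them, $\ell$ depends only on $n$ and $J$.
\begin{itemize}
\item[(W1)] $\|\Op(f)\|\lesssim\|f\|_{C^\ell}$. The Moyal expansion of $\Op(f)\Op(g)$, truncated after order $J$, has error $\lesssim\hbar^{J+1}\|f\|_{C^\ell}\|g\|_{C^\ell}$.
\item[(W2)] $\Op(f^{(j)})e_m$ is a multiple of $e_{m+j}$.
\item[(W3)] $\Op(F(I))=\sum_{k\le J}\hbar^k(L_kF)(\hat I)+\O(\hbar^{J+1}\|F\|_{C^\ell})$, where the $L_k$ are differential operators and $L_0=\mathrm{Id}$. Conversely, $F(\hat I)$ has a Weyl symbol of the same form.
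\end{itemize}
We denote by $\{f,g\}_*=\sum_k\hbar^kM_k(f,g)$ the formal symbol of $\frac\ii\hbar[\Op(f),\Op(g)]$. Here $M_0$ is the Poisson bracket, and $M_k$ has order at most $k+1$ in each argument. For a formal series $a=\sum\hbar^ka_k$, we write $a^{[J]}=\sum_{k\le J}\hbar^ka_k$.

\subsection*{Birkhoff normal form}

The next statement is due to Sj\"ostrand \cite{Sj}; see also \cite{CV}.

\begin{prop}\label{prop:bnf}
Let $P$ be a well with rationally independent frequencies. There are a unitary Fourier integral operator $U$, a real compactly supported symbol $a^0\sim\sum\hbar^ka^0_k$ and $\delta_0>0$ such that
\[
\bigl(U^*PU-\Op(a^0)\bigr)\Pi_{\delta_0}=\O(\hbar^\infty).
\]
Each $a_k^0$ is invariant up to a function flat at $0$. Near $0$, the function $a_0^0$ is the composition of $p$ with a smooth symplectomorphism.
\end{prop}

We define the smooth function $F^0$ by $(a_0^0)^{(0)}=F^0(I)$. Its Taylor series is the Birkhoff normal form.

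\begin{remark}\label{rem:generic}
Fix $\alpha$ and an invertible $Q$. For a given $e$, the failure of either part of (T2) imposes at least $n-1$ independent linear conditions on $F'''(0)$. Indeed $F'''(e,e,\cdot)$, respectively $F'''(e,\cdot,\cdot)$, must then vanish on $(Qe)^\perp$. Since $e$ varies in a sphere of dimension $n-2$, (T2) is open and dense.

Similarly, the failure of $F_2,\dots,F_{2n}$ to separate two given points of the simplex, or a given tangent direction, imposes $2n-1$ conditions, against at most $2n-2$ parameters. So separation is open and dense.

For Schr\"odinger operators, the coefficient of $I^\beta$ in $F$ is a non-zero multiple of the coefficient of $x^{2\beta}$ in $V$, plus a function of the coefficients of lower degree. These conditions are therefore open and dense among potentials too.
\end{remark}

\section{Division by the resonances}\label{sec:div}

From here to the end of Section~\ref{sec:nf}, $P$ is a twisted well. We fix a small $\kappa>0$, to be chosen in Section~\ref{sec:nf}. For small $\rho>0$ put
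\[
\lambda_0=\rho^{-3},\qquad\lambda_{\nu+1}=\lambda_\nu^{1+\kappa},\qquad B_\nu=\{|z|\le\rho(1+2^{-\nu})\}.
\]
At a fixed stage $\nu$ we write $\lambda,\lambda_+,B,B_+$ for $\lambda_\nu,\lambda_{\nu+1},B_\nu,B_{\nu+1}$. We also set
\[
K=\lambda^{\kappa/3},\qquad\mu=K\lambda,\qquad\text{so that}\quad\lambda_+=K^2\mu .
\]
We insert equally spaced concentric balls $B_+\subset B'\subset B''\subset B'''\subset B$. For small $\rho$, consecutive radii differ by at least $\lambda^{-1/2}$. We use the norms
\[
\|f\|_{r,\lambda}=\max_{|\beta|\le r}\lambda^{-|\beta|}\|\partial^\beta f\|_\infty,
\]
and we add a set to the subscript when the supremum is taken only over that set.

Implicit constants may depend on $\kappa$ and on orders of differentiation, but never on $\rho$, $\nu$ or a weight $j$. The same holds for the constants in $\O(\lambda^{-\infty})$. The notation $o(1)$ refers to $\rho\to0$, uniformly in $\nu$.

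Let $F$ be a smooth real function. For $j\ne0$ put $e=j/|j|$ and $d_j(z)=e\cdot\nabla F(I(z))$. In this section we assume
\begin{equation}\label{eq:F}
\|F-F^0\|_{C^5}=o(1),\qquad|\partial^\beta d_j|\lesssim\mu^{|\beta|-2}\quad\text{for }|\beta|\ge2 .
\end{equation}
Note that
\begin{equation}\label{eq:grad}
|\nabla d_j|^2=\sum_l(F''(I)e)_l^2\,|z_l|^2 .
\end{equation}
Let $Z_j=\{z\in B'\mid d_j=0,\ |\nabla d_j|\ge\lambda^{-2}\}$. We call $j$ \emph{exceptional} if the coordinates of $Q^{-1}\alpha$ are not all of the same strict sign, and $|d_j|<\mu^{-2}$, $|\nabla d_j|<\mu^{-1}$ at some point of $B_+$.

The following lemma is an approximate and quantitative version of the classical division by a resonance (compare \cite{Ro}), adapted to the singularities of the torus action.

\begin{lemma}\label{lem:div}
There are real linear operators $\mathcal D_j=-\mathcal D_{-j}$, with values in $C^\infty_0(B')$, such that
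\[
\|\mathcal D_jf\|_{r,K\mu}\lesssim\lambda^3\|f\|_{2r+3,\mu,B'}\qquad\text{for all }r.
\]
Moreover, if $f$ has weight $j$, then
\begin{equation}\label{eq:div}
\sup_{B_+}|f-d_j\mathcal D_jf|\lesssim K\sup_{Z_j}|f|+K^{-r/2}\|f\|_{2r+3,\lambda}.
\end{equation}
Estimate \eqref{eq:div} holds for all $r$ if $j$ is not exceptional, and for $r\le c|j|$ otherwise, where $c>0$ is a constant.
\end{lemma}

\begin{proof}
Cover $B_+$, with bounded overlap, by balls of radius $c_1/\mu$ centered in $B_+$, where $c_1$ is a small constant. Using a partition of unity, it is enough to define the quotient on one such ball. Write its points as $z_*+w/\mu$, $|w|\le c_1$, and put $d=\mu^2d_j$. By \eqref{eq:F}, the $w$-derivatives of $d$ of order at least two are bounded.

\emph{Case 1: $|\nabla d(0)|\ge1$.} On $|w|\le10c_1$, the gradient of $d/|\nabla d(0)|$ is within $1/10$ of a fixed unit vector. If $d$ has no zero in $|w|\le2c_1$, then $|d|\gtrsim|\nabla d(0)|$ on $|w|\le c_1$, and we take $f/d$. Otherwise let $\pi$ be the projection onto $\{d=0\}$ along that vector, and take $(f-f\circ\pi)/d$. The error is at most $\sup_{Z_j}|f|$.

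\emph{Case 2: $|\nabla d(0)|<1\le|d(0)|$.} We take $f/d$.

In the remaining cases $|d(0)|<1$ and $|\nabla d(0)|<1$. In particular $e\cdot\alpha=o(1)$.

\emph{Case 3: the coordinates of $Q^{-1}\alpha$ have the same strict sign.} The vector $F''e$ has length $\gtrsim1$ and is almost orthogonal to $Q^{-1}\alpha$. So it has one coordinate $\ge2c$ and one coordinate $\le-2c$. Since $\partial^2_{x_l}d_j=(F''e)_l+o(1)$, we can write $w=(x,y,w')$ with $\partial_x^2d\ge c$ and $\partial_y^2d\le-c$, on any fixed large ball in $w$.

Let $b(y,w')=-\min_xd$. Then $\partial_y^2b\ge c$. By the Morse lemma with parameters, we can replace $x$ by a coordinate $X$ in which $d=X^2-b$, with uniform bounds on all derivatives. Write
\[
f=f_{\rm ev}(X^2,y,w')+Xf_{\rm odd}(X^2,y,w'),
\]
and extend $f_{\rm ev}$ and $f_{\rm odd}$ to negative values of their first argument by the fixed extension operator. Taking difference quotients between $X^2$ and $b$ gives
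\[
f=d\,g+f_0(y,w')+Xf_1(y,w'),
\]
where the $C^r$ norms of $g,f_0,f_1$ in $w$ are $\lesssim\|f\|_{2r+3,\mu,B'}$. Let $\zeta\in C_0^\infty(-1,1)$ be equal to $1$ near $0$. We take as quotient
\[
g+\bigl(1-\zeta(Kd)\bigr)(f_0+Xf_1)/d .
\]
It satisfies the first estimate of the lemma. The error is $\zeta(Kd)(f_0+Xf_1)$, and $b\ge-1/K$ on its support.

Where $b\ge1/K$, the two points $X=\pm\sqrt b$ belong to $Z_j$, so that $|f_0|+|f_1|\lesssim K^{1/2}\sup_{Z_j}|f|$. Now start from a point where $b\ge-1/K$, and move $y$ in a direction in which $b$ does not decrease. By convexity, $b\ge1/K$ at all distances between $CK^{-1/2}$ and $2CK^{-1/2}$. On the whole segment, $f_0$ and $f_1$ differ from polynomials in $y$ of degree less than $r$ by $\O(K^{-r/2}\|f\|_{2r+3,\mu})$. Such a polynomial is bounded on the segment by a constant times its supremum on the second half. This proves \eqref{eq:div}.

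\emph{Case 4: otherwise.} Then $j$ is exceptional, and we take the quotient $0$. The products $e_l(Qe)_l$ cannot all vanish, because the principal minor of $Q$ on the support of $e$ is non-zero. By compactness there is an $l$ with $|e_l|\ge c$ and $|(F''e)_l|\ge c$. By \eqref{eq:grad}, $|z_l|\lesssim1/\mu$ on our ball. Since $f$ vanishes to order $|j_l|\ge c|j|$ on $\{z_l=0\}$, we get $|f|\lesssim K^{-r}\|f\|_{r,\lambda}$ for $r\le c|j|$.
\end{proof}

\section{A sequence of normal forms}\label{sec:seq}

Starting from $a^0$, we define formal symbols $a^\nu=\sum\hbar^ka^\nu_k$. At stage $\nu$, write $a=a^\nu$ and
\[
a_0^{(0)}=F(I),\qquad R=a-a^{(0)}.
\]
Let $\chi$ be a radial cutoff, equal to $1$ on $B''$ and supported in $B'''$, with $\|\chi\|_{r,\lambda}\lesssim1$. Let $\mathcal S$ be a smooth radial Fourier cutoff at frequency $\lambda_+$, so that
\[
\|\mathcal Sg\|_{r,\lambda_+}\lesssim\|g\|_\infty,\qquad\|g-\mathcal Sg\|_{C^1}\lesssim\lambda_+^{1-r}\|g\|_{C^r}.
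\]
Working coefficient by coefficient in $\hbar$, put
\begin{equation}\label{eq:G}
g=\sum_{0<|j|\le\mu}\frac1{\ii|j|}\bigl(\mathcal D_jR^{(j)}\bigr)^{(j)},\qquad G=\chi\,\mathcal Sg .
\end{equation}
These series are real. We solve $\partial_ta(t)=\{G,a(t)\}_*$ with $a(0)=a$, and we set $a^{\nu+1}=a(1)$.

Call the stage $\nu$ \emph{admissible} if $\|g_0^{\nu'}\|_\infty\le\lambda_{\nu'+1}^{-20}$ for all $\nu'<\nu$. The next lemma shows in particular that the operators $\mathcal D_j$ are defined at an admissible stage.

\begin{lemma}\label{lem:apriori}
At an admissible stage, \eqref{eq:F} holds, and
\[
\|a_k\|_{r,\lambda}\le C_{k,r}\,\lambda^{q_k}\qquad\text{for all }k,r,
\]
where $q_k$ depends only on $n,\kappa,k$. The intermediate symbols $a(t)$ of the preceding step satisfy the same bounds.
\end{lemma}

\begin{proof}
Let $\phi^t$ be the Hamiltonian flow of $G_0$ at one of the earlier steps. In the variable $\lambda_+z$, its vector field has uniformly bounded derivatives of every order. Hence
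\[
\|f\circ\phi^t\|_{r,\lambda_+}\le C_r\|f\|_{r,\lambda_+}\le C_r\|f\|_{r,\lambda}.
\]
Since $a_0(t)=a_0\circ\phi^t$, we get $\|a^\nu_0\|_{r,\lambda_\nu}\le C_r^{\nu+1}\lesssim\lambda_\nu$.

Moreover $\|G_0\|_{C^{12}}\lesssim\lambda_+^{-8}$. So the composition of the successive time-one flows is within $o(1)$ of the identity in $C^{10}$. This gives the first part of \eqref{eq:F}, and also $\|d_j\|_{C^2}\lesssim1$. The second part follows by interpolating between this bound and $\|d_j\|_{C^N}\lesssim\lambda^{N+3}$, with $N$ large.

For $k\ge1$ we use induction on $k$. The coefficient $a_k(t)$ solves
\[
\partial_ta_k=\{G_0,a_k\}+\sum_{l+k_1+k_2=k,\ k_2<k}M_l(G_{k_1},a_{k_2}).
\]
By Lemma~\ref{lem:div}, $\|G_{k_1}\|_{r,\lambda_+}\lesssim\|g_{k_1}\|_\infty\lesssim\lambda^{2n+3}\|a_{k_1}\|_{3,\lambda}$ for every $r$. Put $x_\nu(r)=1+\|a^\nu_k\|_{r,\lambda_\nu}$. Duhamel's formula and the induction hypothesis give
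\[
x_{\nu+1}(r)\le C_r\bigl(x_\nu(r)+\lambda_\nu^{C}x_\nu(3)\bigr),
\]
with an exponent $C$ independent of $r$. Since $\prod_{\nu'<\nu}\lambda_{\nu'}\le\lambda_\nu^{1/\kappa}$, the case $r=3$ yields $x_\nu(3)\lesssim\lambda_\nu^{C/\kappa+1}$. Inserting this, we obtain $x_\nu(r)\lesssim\lambda_\nu^{C+C/\kappa+2}$ for every $r$.
\end{proof}

We record two consequences. Integration by parts on $\T^n$, and interpolation on balls of radius $1/\mu$, give respectively
\begin{equation}\label{eq:interp}
\sum_{|j|>\mu}\|R_k^{(j)}\|_{C^\ell}=\O(\lambda^{-\infty}),\qquad
\|R_k\|_{C^\ell(B''')}\lesssim\mu^\ell\sup_B|R_k|+\O(\lambda^{-\infty}).
\end{equation}
In both cases the error is bounded by $C_rK^{-r}$ times a power of $\lambda$ independent of $r$, for every large $r$.

Given an integer $J$, we denote by $\Lambda$ any power of $\lambda$ whose exponent depends only on $n$, $\kappa$ and $J$. It may change from line to line. It absorbs multiplicative constants when $\lambda$ is large.

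\begin{lemma}\label{lem:quasi}
At an admissible stage, let $u$ be a unit vector in the range of $\Pi_{\delta_0/4}$, and let $|E|\le1$. If $\hbar\le1/\Lambda$, then
\[
\dist(E,\Spec P)\le2\bigl\|(\Op(a^{[J]})-E)u\bigr\|+\hbar^J\Lambda .
\]
\end{lemma}

\begin{proof}
At each earlier step put $W(t)=\exp(\ii t\Op(G^{[J]})/\hbar)$. By (W1) and Lemma~\ref{lem:apriori}, the $t$-derivative of $W(t)^*\Op(a(t)^{[J]})W(t)$ has norm at most $\hbar^J\Lambda$. The ordered product $W$ of the operators $W(1)$ therefore satisfies
\[
\|W\Op(a^0)W^*-\Op(a^{[J]})\|\le\hbar^J\Lambda .
\]
Choose a smooth cutoff $\theta(I)$ which, on $\R^n_{\ge0}$, equals $1$ for $\sum I_l\le\delta_0/2$ and vanishes for $\sum I_l\ge\delta_0$. It is constant near the supports of all the $G$'s. By (W1) and (W3), $\|[W,\theta(\hat I)]\|\le\hbar^J\Lambda$. So $v=\theta(\hat I)W^*u$ is within $\hbar^J\Lambda$ of $W^*u$, and lies in the range of $\Pi_{\delta_0}$. By Proposition~\ref{prop:bnf}, $Uv$ is a quasimode for $P$ with the stated error.
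\end{proof}

\section{Avoided crossings}\label{sec:cross}

We now assume that the levels of $P$ cross near $0$, with exponent $A$. Fix integers $J$ and $s$, and put
\[
[R]_h=\sum_{k\le J}h^k\sup_B|R_k| .
\]
At an admissible stage, we call $(h,\varepsilon)$ a \emph{good pair} if
\begin{equation}\label{eq:good}
h\le\lambda^{-b},\qquad\max\bigl([R]_h,\ h^{J/4},\ \lambda^{-s}\bigr)\le\varepsilon\le h^{3A+4}.
\end{equation}
The exponent $b=b(J)$ is chosen so large that each of the finitely many quantities $\Lambda$ in this section is at most $h^{-1/100}$. We also assume that $\lambda$ exceeds a threshold $\lambda_*(J,s)$. Then the errors $\O(\lambda^{-\infty})$, $\O(h^\infty)$ and $h^J\Lambda$ that occur below are all at most $\varepsilon^2$. Apart from this threshold, the smallness required of $\rho$ does not depend on $J$ or $s$.

The following proposition is the only place where the spectral hypothesis is used.

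\begin{prop}\label{prop:cross}
Let $(h,\varepsilon)$ be a good pair, $0<|j|\le\mu$ and $z\in Z_j$. Then
\[
\sum_{k\le J}h^k|R_k^{(j)}(z)|\le\Lambda\,h^{1/20}\,\varepsilon .
\]
\end{prop}

\begin{proof}
Put $t=h^{1/10}$, $e=j/|j|$ and $\Sigma=\{I\mid e\cdot\nabla F(I)=0\}$. Since $I(z)\in\Sigma$, we have $e\cdot\alpha=o(1)$. By \eqref{eq:F} and compactness, the following hold near $I(z)$: the matrix $F''$ is uniformly invertible, $\Sigma$ is a uniformly smooth hypersurface of class $C^4$, and the two jets in (T2) have norm at least $c>0$.

\paragraph{Step 1 (\emph{A simple resonance}).}
We find $I^*\in\Sigma$, within $\Lambda t$ of $I(z)$ and with all coordinates at least $t/2$, such that
\begin{equation}\label{eq:star}
|e\cdot F''(I^*)I^*|\ge t^3,\qquad|e\cdot F''(I^*)e|\ge t^3,\qquad|j'\cdot\nabla F(I^*)|\ge t^3
\end{equation}
for all $j'\in\Z^n\setminus\R j$ with $|j'|\le2\mu$.

By \eqref{eq:grad} and the definition of $Z_j$, there is an $l$ for which $I_l(z)$ and $|(F''e)_l|$ are at least $1/\Lambda$. Increase the other coordinates of $I(z)$ by $t$. Then correct $I_l$, by at most $\Lambda t$, to return to $\Sigma$. All coordinates of the resulting point are at least $t$.

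Consider the disc of radius $t/2$ in $\Sigma$ around this point. On it, $e\cdot F''(I)I$ is bounded in $C^3$, and its $2$-jet at the center has norm at least $c$. So its modulus is $\gtrsim t^2$ at some point within $t/4$ of the center, and hence on a subdisc $D$ of radius $ct^2$.

Given $j'$, let $e'$ be the unit vector along the component of $j'$ orthogonal to $j$. That component has length at least $1/|j|$, so $|j'\cdot\nabla F|\ge|e'\cdot\nabla F|/\mu$ on $\Sigma$. The gradient of $e'\cdot\nabla F$ along $\Sigma$ is bounded below, because $F''e$ and $F''e'$ are uniformly independent. Likewise, either $e\cdot F''e$ or its gradient along $\Sigma$ is bounded below on $D$. Each of these $\O(\mu^n)$ functions has modulus less than $t^2\mu^{-n-1}$ only on a fraction $\O(\mu^{-n-1})$ of $D$. Any remaining point of $D$ satisfies \eqref{eq:star}.

\paragraph{Step 2 (\emph{Two unperturbed levels cross}).}
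By (W3), $\Op\bigl((a^{(0)})^{[J]}\bigr)$ is within $h^J\Lambda$ of a diagonal operator $H=\tilde F(\hat I,\hbar)$, for $\hbar\le2h$. Here $\tilde F=F+\hbar\tilde F_1$, with $\|\tilde F_1\|_{C^3}\le\Lambda$. The eigenvalues of $H$ are
\[
E_m(\hbar)=\tilde F(\hbar(m+\half),\hbar).
\]
Fix $\hbar^*\in[5h/4,7h/4]$, and choose $m$ with $\hbar^*(m+\half)=I^*+\O(h)$. All the vectors $m+j'$ with $|j'|\le2\mu$ belong to $\N^n$. Put $\gamma=E_{m+j}-E_m$. Since $I^*\in\Sigma$, we have $|\gamma(\hbar^*)|\le h^2\Lambda$.

For $|\hbar-\hbar^*|\le h^{3/2}$, the point $I=\hbar(m+\half)$ is $I^*+\O(h^{1/2})$, and
\[
\gamma'(\hbar)=j\cdot F''(I)I+j\cdot\nabla F(I)+\O(h\Lambda)=j\cdot F''(I^*)I^*+\O(h^{1/2}\Lambda).
\]
So $|\gamma'|\ge t^3/2$ there, and $\gamma$ vanishes at a point $\hbar_0$ with $|\hbar_0-\hbar^*|\le h^{17/10}\Lambda$.

We claim that at $\hbar=\hbar_0$,
\begin{equation}\label{eq:gap}
|E_{m+j'}-E_m|\ge2h^3\qquad\text{for }|j'|\le2\mu,\ j'\ne0,j .
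\end{equation}
If $j'\notin\R j$, the difference is $\hbar_0\bigl(j'\cdot\nabla F(I^*)+\O(h^{1/2}\Lambda)\bigr)$, and \eqref{eq:star} applies. If $j'=\sigma j$, consider the function $\sigma\mapsto E_{m+\sigma j}-E_m$ for real $\sigma$. It vanishes at $0$ and $1$, and its second derivative has modulus at least $h^2|j|^2t^3/2$. Its modulus is therefore at least $\frac14h^2t^3|j'|\,|j'-j|\ge2h^3$.

\paragraph{Step 3 (\emph{The spectrum follows a hyperbola}).}
Let $S=\sum_{0<|j'|\le\mu}\Op\bigl(\chi\,(R^{(j')})^{[J]}\bigr)$. By \eqref{eq:interp} and (W1), $\|S\|\le\varepsilon\Lambda$. By (W2), $S$ has zero diagonal. Put $w(\hbar)=\langle Se_m,e_{m+j}\rangle$ and $w=w(\hbar_0)$. The scaling $z\mapsto\sqrt\hbar\,z$ makes the Hermite basis independent of $\hbar$, and shows that $|w'(\hbar)|\le\varepsilon\Lambda/h$.

Let $|\hbar-\hbar_0|\le\tau$, where $\tau=\varepsilon/h$. The matrix
\[
\begin{pmatrix}E_m(\hbar)&\bar w\\ w&E_{m+j}(\hbar)\end{pmatrix}
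\quad\text{has the eigenvalue}\quad
E(\hbar)=\frac{E_m+E_{m+j}}2+\sqrt{\frac{\gamma^2}4+|w|^2}.
\]
Let $u_0$ be a corresponding unit vector in the span of $e_m$ and $e_{m+j}$. Let $\pi$ be the orthogonal projector onto the complement of this span. Then
\[
(H+S-E)u_0=\pi Su_0+\O(\varepsilon\Lambda\tau/h).
\]
The vector $\pi Su_0$ is a combination of the $e_{m+j'}$ that occur in \eqref{eq:gap}. Since $\tau\Lambda\ll h^3$, we have $|E_{m+j'}-E|\ge h^3$ for these. So $u=u_0-(H-E)^{-1}\pi Su_0$ is well defined, $\|u\|\ge1$, and
\[
\|(H+S-E)u\|\le\varepsilon^2h^{-3}\Lambda .
\]

The operator $\Op(a^{[J]})-H-S$ consists of the error in (W3), the weights larger than $\mu$, and $\Op((1-\chi)R^{[J]})$. The first two are $\O(\varepsilon^2)$. The third is $\O(h^J\Lambda)$ on $u$, because $u=\theta(\hat I)u$ for a cutoff $\theta$, with derivatives bounded by powers of $\lambda$, such that $\theta\circ I$ is supported in $B''$. Lemma~\ref{lem:quasi} now gives
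\begin{equation}\label{eq:hyp}
\dist(E(\hbar),\Spec P)\le\varepsilon^2h^{-4}\qquad\text{for }|\hbar-\hbar_0|\le\tau .
\end{equation}

\paragraph{Step 4 (\emph{The hyperbola is nearly degenerate}).}
Suppose $w\ne0$, and put $x=\gamma'(\hbar_0)(\hbar-\hbar_0)/2$. Since $t^3\tau/4\ge\varepsilon\Lambda\ge|w|$, the variable $x$ covers $[-|w|,|w|]$ as $\hbar$ covers the interval $|\hbar-\hbar_0|\le\tau$. On this interval, $E_m$, $E_{m+j}$ and all functions in $\mathcal F_h$ are affine up to $\O(\eta)$, where
\[
\eta=\tau^2h^{-A}=\varepsilon^2h^{-A-2}.
\]
Also $E(\hbar)=o(1)$, so Definition~\ref{def:cross} applies to the spectrum near $E(\hbar)$. Let $L\le h^{-A}$ be the cardinality of $\mathcal F_h$. By \eqref{eq:hyp}, there are $L$ affine functions such that, at every $x\in[-|w|,|w|]$, one of them is within $\O(\eta)$ of $\sqrt{x^2+|w|^2}$.

Among $2L+1$ equally spaced values of $x$, three are served by the same affine function. Their mutual distances are at least $|w|/L$. So the second divided difference of $\sqrt{x^2+|w|^2}$ at these three points is $\O(\eta L^2/|w|^2)$. It is also $\gtrsim1/|w|$, because the second derivative of this function is at least $2^{-3/2}/|w|$ on the interval. Hence
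\[
|w|\lesssim\eta L^2\le\varepsilon^2h^{-3A-2}\le\varepsilon h^2 .
\]

\paragraph{Step 5 (\emph{From the matrix element to the symbol}).}
Let $f=\chi\sum_{k\le J}\hbar_0^kR_k^{(j)}$. By (W2), $|w|=\|\Op(f)e_m\|$. The function $|f|^2$ is invariant. By (W1) and (W3), its value on the torus $\{I=\hbar_0(m+\half)\}$ is $|w|^2+\O(h\varepsilon^2\Lambda)$.

This torus passes within $\Lambda t^{1/2}$ of $z$, and $\|f\|_{C^1}\le\varepsilon\Lambda$. Therefore
\[
\Bigl|\sum_{k\le J}\hbar_0^kR_k^{(j)}(z)\Bigr|\le\Lambda t^{1/2}\varepsilon .
\]
Apply this to $J+1$ equally spaced values of $\hbar^*$. The corresponding numbers $\hbar_0/h$ are separated by a constant, and inverting their Vandermonde matrix proves the proposition.
\end{proof}

\begin{prop}\label{prop:step}
There is a number $j_*(J,s)$ with the following property. Let $(h,\varepsilon)$ be a good pair at stage $\nu$, and suppose that no $j$ with $|j|\le j_*$ is exceptional. Then the stage $\nu+1$ is admissible, and
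\[
\sum_{k\le J}h^k\|g_k\|_\infty\le\Lambda\varepsilon,\qquad[R^{\nu+1}]_h\le h^{1/40}\varepsilon .
\]
\end{prop}

\begin{proof}
The bound on $g$ follows from Lemma~\ref{lem:div} and \eqref{eq:interp}. It implies admissibility. It also gives the same bound for the finitely many derivatives of $G$ used below.

We measure formal series by $\sum_{k\le J}h^k\sup_{B_+}|\cdot|$. Taylor's formula reads
\[
a^{\nu+1}=a^{(0)}+R+\{G,a\}_*+\int_0^1(1-t)\{G,\{G,a(t)\}_*\}_*\,dt .
\]
By Lemma~\ref{lem:apriori}, the integral is at most $\Lambda\varepsilon^2$. In $\{G,a\}_*$, the term $\{G,R_0\}$ is at most $\Lambda\varepsilon^2$. The terms with an additional power of $\hbar$, coming from $a_k$ or $M_k$ with $k\ge1$, are at most $\Lambda h\varepsilon$.

This leaves $\{G,F(I)\}$. The $C^r$ norm of $g_k$ is at most $C_r\Lambda(K\mu)^r$, and $\lambda_+=K\cdot K\mu$. So on $B_+$ we may replace $G$ by $g$, with an error $\O(\lambda^{-\infty})$. By \eqref{eq:G},
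\[
R+\{g,F(I)\}=\sum_{0<|j|\le\mu}\bigl(R^{(j)}-d_j\mathcal D_jR^{(j)}\bigr)^{(j)}+\sum_{|j|>\mu}R^{(j)} .
\]
Choose $r$, depending on $J$ and $s$, so that the total contribution of the last term of \eqref{eq:div} is at most $\lambda^{-2s}$. Put $j_*=r/c$. By \eqref{eq:div}, \eqref{eq:interp} and Proposition~\ref{prop:cross}, the right-hand side is at most $\Lambda h^{1/20}\varepsilon$.

Thus on $B_+$ the series $a^{\nu+1}$ is within $\Lambda h^{1/20}\varepsilon$ of the invariant series $a^{(0)}$. Its non-invariant part is at most twice as large.
\end{proof}

\section{The exact normal form}\label{sec:nf}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose, in this order,
\[
M=3A+5,\qquad\kappa=\frac1{80M},\qquad J=4M,\qquad b\ge b(J),\qquad s=bM,
\]
where we may take $A$ and $b$ to be integers. Then choose $\rho$ small. Put $h_\nu=\lambda_\nu^{-b}$. We claim that every stage is admissible, and that $(h_\nu,h_\nu^M)$ is a good pair at stage $\nu$.

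At stage $0$ each $R_k$ is flat at the origin. So $[R^0]_{h_0}=\O(\rho^\infty)\le\rho^{3bM}=h_0^M$. For small $\rho$ we also have $\lambda_0\ge\lambda_*(J,s)$. An exceptional $j$ satisfies $j\cdot\alpha/|j|=o(1)$, and $\alpha$ is non-resonant. So for small $\rho$, no $j$ with $|j|\le j_*(J,s)$ is exceptional at any admissible stage. Proposition~\ref{prop:step} now gives, by induction,
\[
[R^{\nu+1}]_{h_{\nu+1}}\le[R^{\nu+1}]_{h_\nu}\le h_\nu^{M+1/40}=h_\nu^{M(1+2\kappa)}\le h_{\nu+1}^M .
\]
This proves the claim.

Take $b$ large in terms of $N$. Then $\|G_0^\nu\|_{C^{2N+4}}\le\lambda_\nu^{-1}$. The compositions of the time-one flows of $G_0^0,\dots,G_0^\nu$ therefore converge in $C^{2N+2}$ to a symplectomorphism $\varphi$, which is close to the identity. Since $\sup_{B_\nu}|R_0^\nu|\to0$, the function $a^0_0\circ\varphi=\lim a_0^\nu$ is invariant on $\{|z|\le\rho\}$. It is thus a $C^N$ function of $I$ there. Finally, $\varphi(0)$ is a critical point of $a_0^0$ near the origin, so $\varphi(0)=0$. Composing with the symplectomorphism of Proposition~\ref{prop:bnf} finishes the proof.
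\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
Assume (i). We run the preceding construction with $N=2$, and keep $\rho$ fixed from now on. The sequence $a^\nu$ does not depend on $J$, $s$ or $h$, so we are free to estimate it with other values of these parameters.

\paragraph{Step 1 (\emph{Exceptional weights tend to infinity}).}
If the coordinates of $Q^{-1}\alpha$ have the same sign, no weight is exceptional. Otherwise $n=2$, and transversality says that both coordinates of $Qe$ are non-zero when $e\perp\alpha$. By \eqref{eq:grad}, a point which makes $j$ exceptional then satisfies $|z|\lesssim1/\lambda_\nu$. Hence $|j\cdot\nabla F^\nu(0)|\lesssim|j|\lambda_\nu^{-2}$.

Now $a_0^\nu\to a_0^0\circ\varphi$ in $C^2$, and the frequencies at a minimum are symplectic invariants. So $\nabla F^\nu(0)\to\alpha$, and a given $j$ is exceptional at only finitely many stages. Proposition~\ref{prop:step} is therefore available, for any given $J$ and $s$, at all sufficiently late stages.

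\paragraph{Step 2 (\emph{Rapid convergence}).}
We show that
\begin{equation}\label{eq:rapid}
\sup_{B_\nu}|R_k^\nu|=\O(\lambda_\nu^{-\infty})\qquad\text{for every }k .
\end{equation}
First keep $J=4M$. Fix an integer $b'\ge b$, and use $s=b'M$. Suppose that $\nu$ is large and that $[R^\nu]_h\le h^M$ for $h=\lambda_\nu^{-\beta}$, with $b\le\beta\le b'$. By Proposition~\ref{prop:step}, $[R^{\nu+1}]_{h'}\le h'^M$ for every $h'\in[h^{1+2\kappa},h]$. So at each step the exponent $\beta$ can be multiplied by any number between $1$ and $(1+2\kappa)/(1+\kappa)$. After finitely many steps it reaches $b'$, and it can be kept there. Thus $[R^\nu]_h\le h^M$ for $h=\lambda_\nu^{-b'}$ and all large $\nu$.

Now fix $k$, and put $J'=4(M+k)$ and $T=40(k+1)$. Take $b'\ge b(J')(1+\kappa)^T$, $s=b'(M+k)$ and $h=\lambda_\nu^{-b'}$, with $\nu$ large. When $J$ is replaced by $J'$, the new terms in $[R^\nu]_h$ contribute at most $h^{4M}\Lambda$, by Lemma~\ref{lem:apriori}. So $(h,h^{M-1})$ is a good pair for $J'$. Apply Proposition~\ref{prop:step} $T$ times with this same $h$. Condition \eqref{eq:good} persists, and we obtain $[R^{\nu+T}]_h\le h^{M+k}$. In particular $\sup_{B_{\nu+T}}|R_k^{\nu+T}|\le\lambda_\nu^{-b'}$. Since $b'$ is arbitrarily large and $\lambda_{\nu+T}$ is a fixed power of $\lambda_\nu$, this proves \eqref{eq:rapid}.

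\paragraph{Step 3 (\emph{The conjugating operator}).}
By \eqref{eq:rapid}, \eqref{eq:interp} and Lemma~\ref{lem:div}, each $G^\nu_k$ is $\O(\lambda_\nu^{-\infty})$ in every $C^r$ norm. Let $\beta_\nu(t)$ be rescaled copies of a fixed bump function, with integral $1$ and support in $(1-2^{-\nu},1-2^{-\nu-1})$. The coefficients of the formal series $\sum_\nu\beta_\nu(t)G^\nu$ are smooth on $[0,1]\times\R^{2n}$ and supported in $B_0$.

Let $G(t)$ be a real Borel sum of this series. Solve $W'=\frac\ii\hbar\Op(G(t))W$ with $W(0)=\mathrm{Id}$. Then $W(1)$ is a unitary Fourier integral operator whose canonical transformation preserves $B_0$. By Egorov's theorem, the symbol of $W(1)\Op(a^0)W(1)^*$ has the expansion $\lim_\nu a^\nu$. By \eqref{eq:rapid}, all its coefficients are invariant on $\{|z|\le\rho\}$. By (W3) and Borel summation, (iv) holds with $\mathcal V=UW(1)^*$ and any $\delta<\rho^2/2$.

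\paragraph{Step 4 (\emph{The other implications}).}
These are known. If (iv) holds, then (iii) holds with $P_l=\mathcal V\hat I_l\mathcal V^*$ for $l\ge2$.

If (iii) holds, the Hessians commute with $\alpha\cdot I$, so they span the same space as the $I_l$. Eliasson's theorem \cite{El} then writes the principal symbols as a local diffeomorphism applied to $I$. The quantum normal form at such a point gives (iv); see \cite{VN}, or the proof of the normal form theorem in \cite{CPV}.

Microlocally conjugate wells have the same low eigenvalues modulo $\O(\hbar^\infty)$ \cite[Proposition 2.2]{Sj}, so (iv) implies (ii). Finally, the functions of $\hbar\in[h,2h]$ in (ii) are $\O(h^{-n})$ in number, and their second derivatives are $\O(h^{-2})$. So (ii) implies (i).
\end{proof}

\section{Isospectrality}

We first show that a separating Bohr--Sommerfeld function is determined by its Taylor series and its values on the lattice, even though these values come without labels. In this section $|I|=\sum I_l$, and a prime does not denote a derivative.

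\begin{lemma}\label{lem:unique}
Let $\tilde F$ and $\tilde F'$ be smooth functions with the same Taylor series at $(I,\hbar)=(0,0)$. Assume that at $\hbar=0$ this series is the normal form of a separating well. Let $\delta,\delta'>0$ be small. Assume that each $\tilde F'(\hbar(m+\half),\hbar)$ with $\hbar|m|\le\delta'$ is within a uniform $\O(\hbar^\infty)$ of some $\tilde F(\hbar(m'+\half),\hbar)$ with $\hbar|m'|\le\delta$. Then $\tilde F-\tilde F'=\O(\hbar^\infty)$ for $I$ near $0$ in $\R^n_{\ge0}$.
\end{lemma}

\begin{proof}
Regard $f_m=\tilde F(\hbar(m+\half),\hbar)$, and likewise $f'_m$, as functions of $\sigma=\log\hbar$. All their derivatives are bounded. Write $I=\hbar(m+\half)$ and $I'=\hbar(m'+\half)$, and let $r$ be as in the definition of separation. We only consider $I$ with $\hbar^{1/r}\le|I|\le\delta''$, where $\delta''$ is small.

We claim that for $m'\ne m$, the $(r-1)$-jets of $f_m$ and $f_{m'}$ differ by at least $\hbar^2$. This is clear from the values unless $|I'|$ is comparable to $|I|$. At $\hbar=0$ the jet is $\bigl((I\cdot\partial_I)^l\tilde F\bigr)_{l<r}$. An invertible Vandermonde matrix transforms it into $(F_1,\dots,F_r)(I)$, plus a function with gradient $\O(|I|^r)$. By separation and homogeneity, the two jets differ by at least
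\[
\bigl(c|I|^{r-1}-C|I|^r-C\hbar\bigr)\,|I-I'|\ge\hbar^2 .
\]

Let $N\ge3$. There are $L=\O(\hbar^{-n})$ indices $m'$. Among $(r-1)L+1$ points next to $\sigma$, with spacing $\hbar^{n+N}$, there are $r$ at which $f'_m-f_{m'}=\O(\hbar^\infty)$ for the same $m'$. By divided differences, the $(r-1)$-jets of $f'_m$ and $f_{m'}$ at $\sigma$ agree up to $\O(\hbar^N)$. By the claim, this $m'$ is unique and locally constant in $\sigma$, once $|m|$ is large. It is therefore constant on the interval of values of $\hbar$ for which $\hbar^{1/r}\le|I|\le\delta''$.

At the endpoint where $|I|=\hbar^{1/r}$, the jets of $f'_m$ and $f_m$ agree up to $\O(\hbar^\infty)$, because $\tilde F-\tilde F'$ is flat at the origin. So $m'=m$ on the whole interval. Thus $\tilde F-\tilde F'=\O(\hbar^N)$ on the lattice of mesh $\hbar$, for every $N$. Its Taylor coefficients in $\hbar$ then vanish one after the other.
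\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iso}]
The low-lying eigenvalues of a well determine its frequencies. When these are rationally independent, they also determine its formal quantum Birkhoff normal form \cite{GPU,CdV09}. So, after ordering the frequencies, $P$ and $P'$ have the same formal normal form. In particular $P'$ is twisted and transverse.

By Theorem~\ref{thm:equiv}, $P$ satisfies (i). Hence $P'$ satisfies (i), and so it satisfies (iii) and (iv). This proves the first assertion.

Let $(\mathcal V,\tilde F)$ and $(\mathcal V',\tilde F')$ be given by (iv) for $P$ and $P'$. The Taylor series of $\tilde F$ and of $\tilde F'$ both equal the common formal normal form. If $P$ is separating, Lemma~\ref{lem:unique} gives $\tilde F=\tilde F'+\O(\hbar^\infty)$ near $I=0$. Then $\mathcal V'\mathcal V^*$ is the required operator, and its canonical transformation conjugates the principal symbols.
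\end{proof}

\section{Invariant tori}

Theorem~\ref{thm:tori} is proved by the same argument in a simpler model.

\begin{proof}[Proof of Theorem~\ref{thm:tori}]
Let $\vartheta\in\Z^n$ be the Maslov class of $\mathcal T$. The model phase space is $T^*\T^n$, with coordinates $z=(\theta,I)$. The model Hilbert space has the basis $e_m=e^{\ii(m+\vartheta/4)\cdot\theta}$, $m\in\Z^n$. Weyl quantization is given by
\[
\Op\bigl(f(I)e^{\ii j\cdot\theta}\bigr)e_m=f\bigl(\hbar(m+\vartheta/4+j/2)\bigr)\,e_{m+j},
\]
and it satisfies (W1)--(W3). Let $\Pi_\delta$ project onto the $e_m$ with $|\hbar(m+\vartheta/4)-I_0|\le\delta$.

Proposition~\ref{prop:bnf} is replaced by the quantum Birkhoff normal form at a Diophantine torus \cite{CdV77,Po}. It provides a Fourier integral operator $U$, isometric modulo $\O(\hbar^\infty)$ on the range of $\Pi_{\delta_0}$, with $(PU-U\Op(a^0))\Pi_{\delta_0}=\O(\hbar^\infty)$. The coefficients $a^0_k$ are independent of $\theta$, up to functions flat on $\{I=I_0\}$, and $a_0^0$ is $p$ in symplectic coordinates near $\mathcal T$. Nothing more about $U$ is used in Lemma~\ref{lem:quasi}.

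Take $B_\nu=\T^n\times\{|I-I_0|\le\rho(1+2^{-\nu})\}$, and replace $m+\half$ by $m+\vartheta/4$ throughout. In Lemma~\ref{lem:quasi}, let the energy range over a neighborhood of $E$. Now $|\nabla d_j|=|F''e|\ge c$. So only Case 1 of Lemma~\ref{lem:div} occurs, and no weight is exceptional. In Step 1 of Proposition~\ref{prop:cross} there is no boundary to avoid, and the disc is centered at $I(z)$. In Step 3, the bound on $w'$ follows from the formula for $\Op$ above. In Step 4, $E(\hbar)=E+o(1)$.

The rest of Sections~\ref{sec:div}--\ref{sec:cross} is unchanged. So are the induction in the proof of Theorem~\ref{thm:main} and Steps 2 and 3 in the proof of Theorem~\ref{thm:equiv}. They yield a smooth symplectomorphism $\varphi$ such that $a_0^0\circ\varphi$ depends only on $I$ on $\T^n\times\{|I-I_0|\le\rho\}$. Since $\varphi$ moves points by $o(\rho)$, the image of this set is a neighborhood of $\{I=I_0\}$.
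\end{proof}

\section{Final remarks}

\subsection*{The hypotheses}

The second half of (T2) says that the lattice points $\hbar m$ move across the resonances as $\hbar$ varies. Some condition of this kind is necessary. For the Laplacian of a closed manifold, the eigenvalues of $-\hbar^2\Delta$ are parabolas in $\hbar$, and they satisfy Definition~\ref{def:cross} whatever the geodesic flow. In that case $F$ is homogeneous, and $e\cdot F''(I)I$ vanishes identically on $\Sigma_e$.

Transversality is used only to pass from $C^N$ to $C^\infty$. Without it, a resonance may touch a face of $\R^n_{\ge0}$ from outside, where no levels cross. We do not know whether Theorem~\ref{thm:equiv} holds in that case.

\subsection*{Global questions}

Our theorems assume nothing about the dynamics away from the minimum or the torus, and their conclusions are local. They give a neighborhood independent of $\hbar$, but do not say how far it extends. It remains open whether the crossing of levels forces integrability up to the first positive critical value of $p$.

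The proof also uses that $\hbar$ varies continuously. It therefore does not apply as it stands to the Toeplitz operators of \cite{CPV}, for which $\hbar=1/k$. A global statement in that setting would determine a compact toric system from a single eigenvalue sequence, among all quantum Hamiltonians.

\end{document}
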